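\documentclass[aps,a4paper,pre,amsmath,amsfonts,amssymb,nofootinbib]{revtex4}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\I{\mathbb{I}}
\def\s{\sigma}
\def\A{{\cal A}}
\def\cN{{\cal N}}
\def\cE{{\cal E}}
\def\ha{\widehat{\alpha}}
\def\pa{\phi_{\rm a}}
\def\oZ{\overline{Z}}
\def\uv{\underline{v}}

\begin{document}

\title{The complexity of clusters of all sizes in random $k$-satisfiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The solutions of a random $k$-satisfiability formula form clusters of
very different sizes. Montanari, Ricci-Tersenghi and Semerjian used the
cavity method to compute the complexity, i.e.\ the large deviation rate
of the internal entropy of clusters, and expanded it for large $k$ at
fixed Parisi parameter $m$. We determine this rate rigorously, up to a
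relative error in its size-dependent part that vanishes as
$k\to\infty$. $(i)$ We prove their expression for every real $m$, from
the leading order of the clustering threshold up to the satisfiability
threshold. $(ii)$ At density $2^k\ha$ we obtain the whole curve. It has
a second branch, which the fixed-$m$ expansion does not capture and
which ends at a largest cluster of entropy density
$(1+o(1))(\log 2/k)\log(\log 2/\ha)$. $(iii)$ We show that nearly
isolated solutions disappear at density $2^k\log 2-1-(\log 2)/2+o(1)$,
before condensation. The lower bounds come from following a weighted
count of satisfying subcubes while clauses are added.
\end{abstract}

\maketitle

\section{Introduction}

A $k$-satisfiability ($k$-SAT) formula asks for values of $N$ Boolean
variables that make at least one literal true in each of $M$ clauses of
length $k$. In the random ensemble the clauses are independent and
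uniform, and $N\to\infty$ at fixed density $\alpha=M/N$. Long before the
formula becomes unsatisfiable, its solutions split into exponentially
many clusters \cite{MMZ,ART,ACO}.

These clusters have unequal sizes. The number of those with $e^{N\phi}$
solutions is expected to behave as $e^{N\Sigma(\phi)}$, where $\Sigma$ is
called the complexity \cite{MPR}. Montanari, Ricci-Tersenghi and
Semerjian \cite{MRS}, following \cite{KMRSZ}, computed $\Sigma$ with the
non-rigorous cavity method and derived from it the phase diagram of the
problem. The point of slope $-1$ on the curve appears at the clustering
threshold $\alpha_{\rm d}$ and reaches height zero at the condensation
threshold $\alpha_{\rm c}$. The maximum of the curve vanishes at the
satisfiability threshold $\alpha_{\rm s}$.

The three thresholds have since been studied rigorously. The value of
$\alpha_{\rm s}$ was found up to $o(1)$ in \cite{CP16}, exactly for large
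$k$ in \cite{DSS}, and for every $k\ge3$ in \cite{AV}; its existence for
all $k$ is due to Carenini \cite{Car}. Wang, Yin, Yu and Zhang \cite{WYYZ}
proved that $\alpha_{\rm d}=(2^k/k)(\log k+\log\log k+\gamma_*+o(1))$ with
$\gamma_*\approx0.871$, correcting the constant of \cite{MRS}. He, Li and
Yang \cite{HLY} determined $\alpha_{\rm c}$ for large $k$, and the entropy
below it.\footnote{An appendix of \cite{HLY}, which we have not been able
to consult, also discusses counting clusters by size. The main theorems
of that paper do not determine $\Sigma$.}

Each of these results concerns one point of the curve. The closest
rigorous work on the curve itself deals with symmetric relatives of
$k$-SAT. Coja-Oghlan and Panagiotou \cite{CP12} counted not-all-equal
solutions with atypically few free variables. Sly, Sun and Zhang
\cite{SSZ} analyzed random regular not-all-equal SAT near its threshold,
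exactly for large $k$, on the arc of slopes between $-1$ and $0$. Here we
treat $k$-SAT itself and both sides of that arc. For large $k$:
\begin{enumerate}
\item[$(i)$] We prove the complexity function of \cite{MRS} at every fixed
slope, positive or negative, and extend it down to
$\alpha=(1+\epsilon)2^k\log k/k$.
\item[$(ii)$] For $\alpha$ of order $2^k$ we determine the whole curve. The
formula of \cite{MRS} describes clusters of entropy $o(1/k)$. On the scale
$1/k$ a different law holds, and it gives the size of the largest cluster.
\item[$(iii)$] Near $\alpha_{\rm s}$ we find, for each cluster size, the
density at which clusters of that size disappear. In particular the
smallest clusters undergo a transition strictly before $\alpha_{\rm c}$.
\end{enumerate}

Section~\ref{sec:def} fixes the notation and recalls the cavity
prediction. The results are presented in Sec.~\ref{sec:res}. The upper
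and lower bounds are proved in Secs.~\ref{sec:up} and \ref{sec:low}, and
Sec.~\ref{sec:con} lists open questions. Two appendices contain the
technical estimates needed for the lower bound.

\section{Clusters and their complexity}
\label{sec:def}

\subsection{Some definitions}

The formula has $\lfloor\alpha N\rfloor$ independent clauses, each uniform
among the $2^k\binom Nk$ possible ones. Assignments are denoted
$\s\in\{\pm1\}^N$, and distances between them are Hamming distances. A
\emph{cluster} is a connected component of the set of solutions, two
solutions being adjacent if they differ in one variable. A cluster of
$2^{xN}$ solutions is said to have \emph{dimension} $x$; its internal
entropy density is $\phi=x\log2$. We write $\cN(I)$ for the number of
clusters with dimension in $I$, and `w.h.p.' for `with probability tending
to one as $N\to\infty$'. Set
\begin{equation}
\ha=2^{-k}\alpha\,,\qquad \lambda=k\ha\,,\qquad x_0=e^{-\lambda}\,,\qquad
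d=\frac1{k\lambda\log k}\,,\qquad \pa=\log2+\alpha\log(1-2^{-k})\,.
\end{equation}
Thus $e^{N\pa}$ is the mean number of solutions, to exponential order.

We let $N\to\infty$ first. The symbols $O(\cdot)$ and $o(\cdot)$ refer to
$k\to\infty$. They are uniform in all parameters except the accuracy
$\epsilon$ introduced below. Terms that vanish as $N\to\infty$ at fixed $k$
are written $o_N(1)$, and are absorbed in the other errors when possible.
We ignore the rounding of quantities such as $xN$. The binary entropy is
$H(p)=-p\log p-(1-p)\log(1-p)$.

\subsection{The cavity prediction}

In the cavity method one computes the potential
$\Phi(m)=N^{-1}\log\sum_{\A}|\A|^m$, where $\A$ runs over the clusters,
and obtains $\Sigma$ by Legendre inversion. Section VI of \cite{MRS}
expands $\Phi(m)$ for $k\to\infty$ with $m$ fixed. In our notation, the
results for the intermediate and condensation regimes both read
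\begin{equation}
\Sigma\simeq\pa-x_0-x\log\frac{2x}{e\,x_0}\,,\qquad x=2^{m-1}x_0\,.
\label{eq:cavity}
\end{equation}
The same function arises when clusters are modeled by independent random
subcubes \cite{MZ}.

\section{Cluster sizes in the satisfiable regime of random $k$-SAT}
\label{sec:res}

\subsection{The entropic complexity curve}

Our main result is that $\Sigma=\pa-(1+o(1))J(x)$, where
\begin{equation}
J(x)=x_0+x\log\frac{2x}{e}+\ha\,(e^{kx}-1)
=x_0+x\log\frac{2x}{e\,x_0}+\ha\,(e^{kx}-1-kx)\,.
\label{eq:J}
\end{equation}
The last term is absent from (\ref{eq:cavity}).

\begin{theorem}\label{thm}
Let $0<\epsilon<1/10$, let $k\ge k_0(\epsilon)$, and suppose that
$(1+\epsilon)2^k\log k/k\le\alpha\le2^k\log2$. Put $x_*=1$ if
$\ha\ge\epsilon$, and $x_*=d$ otherwise.
\begin{enumerate}
\item[$(i)$] W.h.p., every interval $I\subset[0,1]$ satisfies
\[
\cN(I)\le\exp\Big\{N\Big[\pa-(1-\epsilon)\inf_{x\in I}J(\min\{x,x_*\})\Big]\Big\}\,.
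\]
\item[$(ii)$] Let $0\le x\le x_*$ be such that $(1+\epsilon)J(x)\le\pa$, and
let $I$ be the set of dimensions within $\epsilon(x+x_0)$ of $x$. Then
w.h.p.
\[
\cN(I)\ge\exp\{N[\pa-(1+\epsilon)J(x)]\}\,.
\]
\end{enumerate}
\end{theorem}

The error is relative to $J$. For $x$ of order $x_0$ the theorem therefore
gives the complexity to within $o(x_0)$, which is the accuracy of
(\ref{eq:cavity}). In the stated range of densities
\begin{equation}
2^{-k}\le x_0\le k^{-\epsilon/2}d\,,\qquad d\ge k^{-3}\,,
\label{eq:scales}
\end{equation}
so every fixed $m$ is covered, even when $x_*=d$.

We shall use the following properties of $J$. It is convex, and increasing
for $x\ge x_0/2$. The inequality $x\log(x/ey)\ge x/3-e^{1/3}y$ at $y=x_0/2$
gives
\begin{equation}
J(x)\ge0.3\,(x+x_0)\,.
\label{eq:J1}
\end{equation}
Finally $|x\log(2x/e)|\le4x\log k$ for $x\ge d$, whence
\begin{equation}
J(x)=(1+o(1))\,\ha\,(e^{kx}-1)\ge\epsilon kx/2
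\qquad\mbox{if $\ha\ge\epsilon$ and $x\ge d$.}
\label{eq:J2}
\end{equation}
In particular $kx=O(1)$ under the hypotheses of part $(ii)$.

\subsection{Intermediate regime}

\begin{corollary}\label{cor:int}
Fix $\ha\in(0,\log2)$ and put $y_+=\log(\log2/\ha)$. The following hold
w.h.p., for fixed $y$, $m$ and $\tau$.
\begin{enumerate}
\item[$(a)$] The largest cluster has dimension $(y_++o(1))/k$.
\item[$(b)$] For $0\le y<y_+$, the number of clusters of dimension at least
$y/k$ is $\exp\{N[\log2-\ha e^y+o(1)]\}$.
\item[$(c)$] For $m\in\mathbb R$, $\Phi(m)=\pa+e^{-\lambda}(2^{m-1}-1+o(1))$.
\item[$(d)$] For $\tau>0$,
$\Phi(\tau k)=\max_{0\le y\le y_+}\,[\log2-\ha e^y+\tau y\log2]+o(1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm} with $\epsilon$ arbitrarily small. We have
$\pa\to\log2-\ha$, and $J(y/k)\to\ha(e^y-1)$ uniformly for bounded $y$.
This gives $(a)$ and $(b)$, and also $(d)$ after grouping clusters by size.
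For $(c)$, the last term of (\ref{eq:J}) is nonnegative, and it is $o(x_0)$
when $x=O(x_0)$. Without it, $mx\log2-J(x)$ has its maximum
$x_0(2^{m-1}-1)$ at $x=2^{m-1}x_0$.
\end{proof}

Part $(c)$ is the potential predicted in \cite{MRS}. Parts $(a)$, $(b)$ and
$(d)$ lie outside the range of that calculation, and extrapolating it gives
the wrong answer. Indeed (\ref{eq:cavity}) at $x=y/k$ tends to the straight
line $\log2-\ha(1+y)$, which vanishes at $y=e^{y_+}-1>y_+$. By part $(d)$
the potential has two transitions at values of $m$ of order $k$. At
$m\simeq k\ha/\log2$ the dominant dimension becomes of order $1/k$, and at
$m\simeq k$ it reaches that of the largest cluster.

\subsection{Condensation regime}

Let $\alpha=2^k\log2-\zeta$ with $\zeta>0$ fixed, and write $x=2^{-k}s$.
Then $2^kx_0\to1$ and $2^k\pa\to\zeta-(\log2)/2$. Hence
$2^k(\pa-J(x))\to\zeta-\zeta(s)$, where
\begin{equation}
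\zeta(s)=1+\frac{\log2}2+s\log\frac{2s}e\,,
\end{equation}
and Theorem~\ref{thm} yields the following.

\begin{corollary}\label{cor:cond}
Fix $s\ge0$. If $\zeta>\zeta(s)$, there are w.h.p.\
$\exp\{N2^{-k}[\zeta-\zeta(s)+o(1)]\}$ clusters of dimension $2^{-k}(s+o(1))$,
for a window $o(1)$ that shrinks slowly enough. If $\zeta<\zeta(s)$, there
is w.h.p.\ no such cluster for large $k$.
\end{corollary}

The values $\zeta(1/2)=(1+\log2)/2$ and $\zeta(1)=(3/2)\log2$ agree with the
known expansions of $\alpha_{\rm s}$ \cite{CP16} and $\alpha_{\rm c}$
\cite{HLY}. The endpoint $s=0$ gives a third threshold,
\begin{equation}
\alpha_{\rm iso}=2^k\log2-1-\frac{\log2}2+o(1)<\alpha_{\rm c}\,.
\end{equation}
Below it there are exponentially many clusters of dimension $o(2^{-k})$.
Above it every cluster has dimension at least $2^{-k}(s_--o(1))$, where
$s_->0$ is the smaller root of $\zeta(s)=\zeta$. The small clusters are only
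\emph{nearly} isolated solutions, because a positive fraction of the
variables occurs in no clause.

\section{Upper bounds on the number of clusters}
\label{sec:up}

\subsection{Poisson formulae and planted measures}

In the proofs, clauses arrive as a Poisson process of rate $N$ on the time
interval $[0,\alpha]$, and each is a list of $k$ independent uniform
literals. Let $F_t$ be the formula at time $t$, and $F=F_\alpha$. We recover
the ensemble of Sec.~\ref{sec:def} by conditioning $F$ to have
$\lfloor\alpha N\rfloor$ clauses, none of which repeats a variable. This
event has probability at least $c_kN^{-1/2}$. It is therefore enough to show
that our assertions are \emph{likely}, meaning that they fail with
probability $O_k(1/N)$.

The event $\cE_t=\{||F_t|-tN|\le N^{2/3}\}$ fails with probability at most
$\exp(-c_kN^{1/3})$. By Markov's inequality, it is likely that polynomially
many nonnegative variables are all at most $e^{\sqrt N}$ times their means.
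We use both facts without further comment.

A \emph{configuration} is a pair $\omega=(\s,W)$, where $W$ is a set of $xN$
variables and $kx=O(1)$. It stands for the subcube through $\s$ in which the
variables of $W$ vary. A literal is \emph{active} if it is true under $\s$
and its variable is outside $W$. With $\theta=e^{-k^2}$, a clause $C$
receives the weight
\begin{equation}
\psi(\omega,C)=\begin{cases}
1&\mbox{if $C$ has an active literal,}\\
\theta&\mbox{if it has none but $\s$ satisfies $C$,}\\
0&\mbox{otherwise.}\end{cases}
\end{equation}
Write $\E_C$ for the average over a uniform clause, and
$\kappa=1-\E_C\psi$. With $\kappa'=2^{-k}(1+x)^k$ we have
$\kappa=(1-\theta)\kappa'+\theta2^{-k}$.

The \emph{planted measure} $\P_\omega$ is the Poisson process whose
intensity is multiplied by $\psi/(1-\kappa)$. The density of $F_t$ under
$\P_\omega$, relative to the original law, is
$\prod_{C\in F_t}\psi(\omega,C)/(1-\kappa)$.

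A clause \emph{supports} $v$ if exactly one of its positions is active, and
this position carries $v$. Under $\P_\omega$, the numbers of clauses of $F_t$
that support the variables $v\notin W$ are independent Poisson variables of
mean $rt$, where
\begin{equation}
r=\frac{k\kappa'}{(1+x)(1-\kappa)}\le2k\kappa\,,\qquad
\lambda\le r\alpha=O(\lambda)\,.
\label{eq:r}
\end{equation}

In the rest of this section $W=\emptyset$, and we write $\P_\s$. Then
$e^{-r\alpha}=(1-o(1))x_0$. On $\cE_\alpha$, the expected number of solutions
with a given property is at most $e^{N(\pa+o_N(1))}$ times the largest
$\P_\s$-probability of that property.

\subsection{Small clusters}

Let $\A(\s)$ be the cluster of $\s$, and $\Gamma(x)=x_0-x+x\log(x/x_0)$.
Part $(b)$ below uses the whitening procedure \cite{ART,MMW}.

\begin{lemma}\label{lem:small}
$(a)$ For $x\le x_0$,
$\P_\s(|\A(\s)|<2^{xN+1})\le\exp\{-N[\Gamma(x)-o(x_0)]\}$.

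$(b)$ For $x_0\le x\le1/k$,
$\P_\s(|\A(\s)|\ge2^{xN})\le\exp\{-N[\Gamma(x)-\lambda kx^2-o(x_0)]\}$.
\end{lemma}

\begin{proof}
The number $n$ of unsupported variables is binomial with parameters $N$ and
$e^{-r\alpha}$.

$(a)$ Let $S$ consist of the first $\min\{n,2x_0N\}$ unsupported variables.
Call a clause offending if it has at least two true positions and all its
true positions carry variables of $S$. The set $S$ depends only on clauses
with one true position. Given $S$, the number of offending clauses is thus
Poisson, with mean $O(\ha k^2x_0^2)N=O(k^{-\epsilon/2})x_0N$. With
$\eta=(\log k)^{-1/2}$, this number exceeds $\eta x_0N$ with probability at
most $e^{-2x_0N}$, which is negligible since $\Gamma(x)\le x_0$.

Otherwise, remove from $S$ one true variable of each offending clause. The
remaining variables of $S$ can be flipped freely, so
$\log_2|\A(\s)|\ge|S|-\eta x_0N$. A cluster smaller than $2^{xN+1}$ then
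requires $n\le(x+\eta x_0)N+1$, and the Chernoff bound gives the claim.

$(b)$ The event $n\ge xN$ has probability at most $e^{-N\Gamma(x)}$. If
$n<xN$, let $S$ start as the set of unsupported variables. Add to it, one at
a time, variables $v$ such that every clause supporting $v$ has another
position in $S\cup\{v\}$. When this process stops, no variable outside $S$
can be the first such variable to flip along a path of solutions from $\s$.
Hence $|\A(\s)|\le2^{|S|}$.

If $|\A(\s)|\ge2^{xN}$, the process therefore passes through a set $S$ of
size $xN$. All variables outside this set are supported. No variable inside
it has a supporting clause whose other positions avoid $S$. By independence,
the probability that such a set exists is at most
\[
(e/x)^{xN}\,\exp\{-\lambda(1-kx)xN\}\,(1-e^{-r\alpha})^{(1-x)N}\,,
\]
which is the stated bound.
\end{proof}

By (\ref{eq:J}), $0\le J(x)-x\log2-\Gamma(x)\le\lambda kx^2$ for $x\le1/k$.
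We divide the number of solutions by the size of their clusters. It is then
likely that, for all $x\le1/k$ with $xN$ an integer, the number of clusters
with size in $[2^{xN},2^{xN+1})$ is at most
\begin{equation}
\exp\{N[\pa-J(x)+2\lambda kx^2+o(x_0)]\}\,.
\label{eq:upsmall}
\end{equation}
For $x\le d$ the error is $o(J)$, by (\ref{eq:J1}). For $\ha\ge\epsilon$ and
$d\le x\le\epsilon/(10k)$ it is at most $\epsilon J/3$, by (\ref{eq:J2}).
Lemma~\ref{lem:small}$(b)$ also shows that (\ref{eq:upsmall}) at $x=d$ bounds
the total number of clusters of dimension at least $d$. This proves
Theorem~\ref{thm}$(i)$, except for $\ha\ge\epsilon$ and $x\ge\epsilon/(10k)$.

\subsection{Large clusters}

For large clusters we count tuples of solutions, as in \cite{RV,BH}. We
choose the tuples with the help of the pinning argument of \cite{Mon,RT}.

\begin{lemma}\label{lem:large}
Let $\ha\ge\epsilon$. The following are likely.

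$(a)$ All clusters have diameter at most $D_0N/k$, where $D_0$ depends only
on $\epsilon$.

$(b)$ For all $x$, the number of clusters of dimension at least $x$ is zero
if $e^{kx}\ge2/\epsilon$, and at most $\exp\{N[\log2-\ha e^{kx}+o(1)]\}$
otherwise.
\end{lemma}

For bounded $kx$ we have $\pa-J(x)=\log2-\ha e^{kx}+o(1)$, and $J$ is bounded
away from zero for $x\ge\epsilon/(10k)$. So the lemma completes the proof of
Theorem~\ref{thm}$(i)$.

\begin{proof}
Let $\uv=(v_1,\dots,v_k)$ be independent uniform variables. For a tuple $T$
of assignments, let $V(T)$ be the mean number of distinct restrictions
$\s_{\uv}$ with $\s\in T$. A random clause is violated by some member of $T$
with probability $2^{-k}V(T)$. Hence $T$ consists of solutions with
probability $e^{-N\ha V(T)}$.

Call $T$ tight if it has at most $p=\lfloor k^{1/3}\rfloor$ members and
diameter at most $k^{-1/2}N$. Since $pH(k^{-1/2})=o(1)$, there are
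$\exp\{N(\log2+o(1))\}$ tight tuples. It is thus likely that for all
$u\le2/\epsilon$
\begin{equation}
\#\{\mbox{tight tuples of solutions with }V\ge u\}\le
\exp\{N[\log2-\ha u+o(1)]\}\,.
\label{eq:tuples}
\end{equation}
In particular none has $V\ge1/\epsilon$. From now on we fix a formula with
this property.

$(a)$ Let $p_0=\lceil1/\epsilon\rceil+1$ and $b=2N\log(p_0)/k$. In a cluster
of diameter at least $p_0b$, we can pick along a path $p_0$ solutions at
distances $0,b,2b,\dots$ from its starting point. They form a tight tuple.
Any two of them agree on $\uv$ with probability at most
$(1-b/N)^k\le p_0^{-2}$. So $V\ge p_0-1/2>1/\epsilon$, which is impossible.

$(b)$ Let $\s$ be uniform in a cluster of dimension at least $x$. Let $h_i$
be the mean entropy of $\s$ at a random variable, given its values at $i$
other independent random variables. This sequence is nonincreasing in
$[0,\log2]$, so $h_i-h_{i+k}=o_N(1)$ for some $i\le\sqrt N$. After
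conditioning on $i$ values, the mean relative entropy between the law of
$\s_{\uv}$ and the product of its marginals is
$\sum_{l<k}(h_i-h_{i+l})=o_N(1)$. The entropy lost by this conditioning is
nonnegative, with mean at most $\sqrt N$. By the inequalities of Markov and
Pinsker, the cluster carries a measure $\nu$ of entropy at least
$N(x\log2-o_N(1))$ under which $\s_{\uv}$ is, on average over $\uv$, within
total variation distance $o_N(1)$ of a product.

Let $\pi_v\le1/2$ be the $\nu$-probability of the less likely value of
$\s_v$, and use a bar for averages over $v$. Then
$\overline{H(\pi)}\ge x\log2-o_N(1)$, and $\overline\pi\le D_0/k$ by $(a)$.
Let $T$ consist of $p$ independent samples from $\nu$, and put
$f(z)=1-(1-z)^p$. The tuple $T$ is tight, so
\begin{equation}
\frac1\epsilon\ge\E V(T)=\E_{\uv}\sum_{S\subset\{1,\dots,k\}}
f\Big(\prod_{i\in S}\pi_{v_i}\prod_{i\notin S}(1-\pi_{v_i})\Big)+o_N(1)\,.
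\label{eq:V}
\end{equation}

By concavity $f(zz')\ge z'f(z)$ for $z,z'\in[0,1]$. The terms with $|S|=1$
therefore give $\overline{f(\pi)}=O(1/k)$. Since
$f(z)\ge\frac12\min\{1,pz\}$, a fraction $O(1/k)$ of the variables has
$\pi_v\ge1/p$, and the others contribute $O(1/(kp))$ to $\overline\pi$. The
variables with $\pi_v<1/\log k$ thus contribute to $\overline{H(\pi)}$ at most
\[
H\big(O(1/(kp))\big)+O(1/k)\,H(1/\log k)=o(1/k)\,.
\]
Consequently the fraction $\xi$ of variables with $\pi_v\ge1/\log k$ satisfies
$kx-o(1)\le k\xi=O(1)$.

Now fix $l\ge0$ and consider a term of (\ref{eq:V}) with $|S|=l$. With
probability $(1-o(1))\xi^l$, we have $\pi_{v_i}\ge1/\log k$ for all $i\in S$
and $\sum_{i\notin S}\pi_{v_i}\le\log\log k$. The argument of $f$ is then at
least $(\log k)^{-l-2}$, so that $f=1-o(1)$. These terms therefore sum to at
least $(k\xi)^l/l!-o(1)$. As $k\xi$ is bounded, summing over $l$ gives
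$\E V(T)\ge e^{kx}-o(1)$. Each of our clusters thus contains a tight tuple
with $V\ge e^{kx}-o(1)$, and (\ref{eq:tuples}) applies.
\end{proof}

\section{Lower bounds on the number of clusters}
\label{sec:low}

Throughout this section and the appendices, $x$ is as in
Theorem~\ref{thm}$(ii)$ and $J=J(x)$.

We count subcubes of dimension $x$, with a penalty for each further variable
that could be freed. Such subcubes are approximate prime implicants, whose
sizes were bounded by a first moment calculation in \cite{BD} and studied with
the cavity method in \cite{ZZ}. Weights on partial assignments that penalize
unsupported variables were introduced in \cite{MMW}.

The plain second moment method fails for $k$-SAT, because solutions lean
toward the majority assignment (see \cite{CP16}). Instead we follow the
logarithm of the count as clauses arrive, and use second moments only to
exclude large overlaps. He, Li and Yang \cite{HLY} use this strategy for the
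number of solutions. Two ingredients adapt it to clusters of prescribed size:
a time-dependent penalty that makes the count a martingale, and a moment bound
on the effect of one clause.

\subsection{A weighted count of subcubes}

Let $\Omega$ be the set of configurations with $|W|=xN$, and put
\begin{equation}
\mu=\frac1{\log k}\,,\qquad \delta=\mu x_0\,,\qquad \rho_*=x_0^{1/3}\,,\qquad
\mu_t=1-(1-\mu)e^{-r(\alpha-t)}\in[\mu,1]\,.
\end{equation}
Note that $\delta=o(J)$. For a formula $G$, let $n(\omega,G)$ be the number of
unsupported variables outside $W$, and define
\begin{equation}
w_t(\omega,G)=\mu_t^{\,n(\omega,G)}\prod_{C\in G}\frac{\psi(\omega,C)}{1-\kappa}\,,
\qquad Z_t(G)=\sum_{\omega\in\Omega}w_t(\omega,G)\,.
\end{equation}
We omit $G$ when $G=F_t$. Under $\P_\omega$, each variable outside $W$
contributes the mean factor $1-(1-\mu_t)e^{-rt}=\mu_0$. Hence for all $t$
\begin{equation}
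\E w_t(\omega)=a:=\mu_0^{(1-x)N}\ge e^{-2x_0N}\,,\qquad
\E Z_t=Z_0=\oZ:=a|\Omega|\,.
\end{equation}

Let $L=-\alpha\log(1-\kappa)$. Then $B=2^{xN}e^{NL}$ is, roughly, the largest
total weight that the $2^{xN}$ representatives of one subcube can have. We have
$H(x)\ge x\log(e/x)-x^2$ and $\log\mu_0\ge-x_0-x_0^2$, while
\[
L\le-\alpha\log(1-2^{-k})+(1+O(2^{-k}))\,\ha\,(e^{kx}-1)\,.
\]
Together with (\ref{eq:J1}), these give
\begin{equation}
N^{-1}\log(\oZ/B)\ge\pa-(1+o(1))J\ge\epsilon J/2\,.
\label{eq:margin}
\end{equation}

The distance of two configurations is that of their assignments, and their
overlap is $\rho=N^{-1}\sum_v\s_v\s'_v$. Let $Q_t(g)$ be the sum of
$w_t(\omega)w_t(\omega')$ over ordered pairs in $\Omega$ at distance at most
$gN$. The next three lemmas are proved in Appendix~\ref{app:pairs}.

\begin{lemma}\label{lem:local}
Let $x\le d$. Let $\omega\in\Omega$, and let $\omega'=(\s',W')$, with $W'$ of
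any size, be at distance at most $4dN$ from $\omega$. Put
$\Delta=\{v\notin W:\ v\in W'\mbox{ or }\s'_v\ne\s_v\}$. Then
\[
\E\Big[w_t(\omega)\prod_{C\in F_t}\psi(\omega',C)\Big]\le a\,z_t^{|\Delta|}\,,
\qquad z_t=K\mu_te^{-rt}\,,
\]
where $K$ depends only on $\epsilon$.
\end{lemma}

\begin{lemma}\label{lem:near}
$(a)$ If $x\le d$, then $\E[Q_\alpha(4d);\cE_\alpha]\le\oZ Be^{o(J)N}$.

$(b)$ If $\ha\ge\epsilon$, then $\E[Q_t(k^{-1/2});\cE_t]\le\oZ Be^{o(J)N}$ for
all $t\le\alpha$.
\end{lemma}

\begin{lemma}\label{lem:reg}
For each $t\le\alpha$, with probability at least $1-\exp(-N^{1/4})$,
\begin{equation}
\sum_{\omega,\omega':\ \rho>\rho_*}w_t(\omega)w_t(\omega')\le\oZ^2e^{-6\delta N}\,,
\qquad
\sum_{\omega:\ (1-\mu_t)n>x_0^{1/2}N}w_t(\omega)\le\oZ e^{-3\delta N}\,.
\label{eq:reg}
\end{equation}
\end{lemma}

Set $\ell=\log\oZ-2\delta N$ and $Y_t(G)=\max\{\log Z_t(G),\ell\}$. Write
$\langle\cdot\rangle$ for the average over independent samples from the Gibbs
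measure $w_t/Z_t$. If (\ref{eq:reg}) holds and $\log Z_t\ge\ell$, the two
events in (\ref{eq:reg}) have exponentially small Gibbs probability. In
particular $N^{-1}\sum_v\langle\s_v\rangle^2=\langle\rho\rangle\le2\rho_*$, and
so
\begin{equation}
\mbox{at most a fraction $q=4\rho_*\le4k^{-1/3}$ of the literals have Gibbs
probability below $1/4$.}
\label{eq:q}
\end{equation}
A clause made of such literals could still destroy almost all of $Z_t$. The
following estimate, proved in Appendix~\ref{app:moment}, controls this
possibility.

\begin{lemma}\label{lem:moment}
Let $\Delta_CY=Y_t(F_t+C)-Y_t(F_t)$, with $C$ an independent uniform clause.
For $N$ large and all $t\le\alpha$, $\E(\Delta_CY)^4\le e^{O(k)}$.
\end{lemma}

\subsection{The evolution of the logarithm}

\begin{lemma}\label{lem:Z}
It is likely that $Z_\alpha\ge\oZ e^{-\delta N}$.
\end{lemma}

\begin{proof}
Let $b_t=1/\mu_t-1$. Let $S=S(\omega,C)$ be the indicator that $C$ supports a
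variable which is unsupported in $F_t$; note that $S=1$ implies $\psi=1$.
Adding $C$ multiplies $Z_t$ by $1+X_C$, where
\begin{equation}
X_C=\frac{\langle\psi\rangle-(1-\kappa)+b_t\langle S\rangle}{1-\kappa}\le\frac2\mu\,.
\end{equation}
Thus $N\E_CX_C=rb_t\langle n\rangle$. Since $\dot\mu_t=-r(1-\mu_t)$, between
arrivals $\log Z_t$ decreases at exactly this rate. Also $\Delta_CY\ge0$
whenever $\log Z_t\le\ell$. Summing the jumps and the continuous variation of
$Y_t$, we obtain
\begin{equation}
\log\oZ-\E Y_\alpha\le N\int_0^\alpha
\E\big[\I(\log Z_t>\ell)\,(X_C-\Delta_CY)\big]\,{\rm d}t\,.
\label{eq:drift}
\end{equation}
By Lemmas~\ref{lem:reg} and \ref{lem:moment}, formulae that violate
(\ref{eq:reg}) contribute $o_N(1)$ to the integrand. Assume then that
(\ref{eq:reg}) holds and $\log Z_t>\ell$.

If $X_C<-7/8$, every literal of $C$ is active with Gibbs probability less than
$1/8$. At most a fraction $8x$ of the variables lie in $W$ with probability
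above $1/8$. By (\ref{eq:q}), such clauses have probability at most $(q+8x)^k$.
For them $X_C-\Delta_CY\le|\Delta_CY|$. By H\"older's inequality and
Lemma~\ref{lem:moment}, they contribute at most
$e^{O(k)}(q+8x)^{3k/4}\le8^{-k}$ to the integrand.

For all other clauses $X_C-\Delta_CY\le X_C-\log(1+X_C)\le2X_C^2$. A uniform
literal is inactive in two configurations of overlap $\rho$ with probability at
most $(1+\rho+8x)/4$. Using primes for the second configuration, and
$\kappa\ge2^{-k}$, we get
\begin{equation}
{\rm Cov}_C(\psi,\psi')\le4^{-k}\big[(1+\rho+8x)^k-1\big]\,,\qquad
\E_C\,SS'\le k^2\,\frac nN\Big(\frac{1+\rho+8x}4\Big)^{k-2}\,.
\label{eq:cov}
\end{equation}
For the second bound, choose the active position of each configuration; all
other positions are inactive in both. Now $b_t^2\le(1-\mu_t)/\mu^2$, so
(\ref{eq:reg}) and (\ref{eq:cov}) give
\[
\E_CX_C^2\le3\big\langle{\rm Cov}_C(\psi,\psi')+b_t^2\,\E_CSS'\big\rangle
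\le3\cdot4^{-k}R+o_N(1)\,,\qquad
R=(1+k^3x_0^{1/2})\,e^{k(\rho_*+8x)}-1\,.
\]
The right hand side of (\ref{eq:drift}) is therefore $O(2^{-k}R+4^{-k})N$.

This is $o(\delta)N$. Indeed, if $\ha\le\log2-k^{-1/4}$, then
$x_0\ge2^{-k}\exp(k^{3/4})$ while $R\le\exp(O(k^{2/3}))$. In the opposite case
$J\le\pa\le k^{-1/4}$, so $kx=O(k^{-1/4})$ by (\ref{eq:J2}). Moreover $x_0$ is
then exponentially small, and $R=O(k^{-1/4})$.

Finally we use the Poincar\'e inequality
\cite[Theorem 18.7]{LP}: a square integrable function $f$ of a Poisson process
with intensity measure $\Lambda$ satisfies
${\rm Var}f\le\int\E[(f(F+C)-f(F))^2]\,\Lambda({\rm d}C)$. With
Lemma~\ref{lem:moment} it gives ${\rm Var}\,Y_\alpha=O_k(N)$. By Chebyshev's
inequality it is likely that $Y_\alpha\ge\log\oZ-\delta N>\ell$, and then
$Y_\alpha=\log Z_\alpha$.
\end{proof}

\subsection{From subcubes to clusters}

We now prove Theorem~\ref{thm}$(ii)$. If $w_\alpha(\omega)>0$, then $\s$ is a
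solution. We discard some configurations, of total expected weight
$O(\oZ e^{-3\delta N})$.

First we discard $\omega$ if more than $\delta N$ clauses have weight $\theta$.
Under $\P_\omega$ their number is Poisson with mean $O(\theta)N$ and is
independent of the supports, so the expected weight lost is at most
$\oZ e^{-3\delta N}$. For each remaining $\omega$, remove from $W$ one true
variable of each such clause. What is left is a subcube of solutions, so
$\A(\s)$ has dimension at least $x-\delta$.

If $x\le d$ we discard more. Apply Lemma~\ref{lem:local} with $W'=\emptyset$,
noting that $z_\alpha=O(\delta)=o(d)$. The expectation of $w_\alpha(\omega)$
times the number of solutions within distance $2dN$ of $\s$ is at most
\[
a\,2^{xN}\sum_{f\ge0}\frac{(z_\alpha N)^f}{f!}=a\,2^{xN}e^{z_\alpha N}\,.
\]
For solutions at distance exactly $2dN$ only the terms $f\ge dN$ occur, and the
bound becomes $ae^{-dN}$. We may thus discard $\omega$ if there is a solution at
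distance exactly $2dN$, or if there are more than $2^{xN}e^{(z_\alpha+3\delta)N}$
within that distance. For the remaining configurations, $\A(\s)$ lies within
distance $2dN$ of $\s$ and has dimension $x+O(\delta)$.

By Lemma~\ref{lem:Z}, it is likely that the remaining configurations have total
weight at least $\oZ e^{-\delta N}/2$. Group them by cluster. Two members of a
group are at distance at most $2dN$ if $x\le d$. They are at distance at most
$k^{-1/2}N$ if $x>d$, by Lemma~\ref{lem:large}$(a)$. In both cases
Lemma~\ref{lem:near} makes it likely that the squared weights of the groups sum
to at most $\oZ Be^{o(J)N}$. By the Cauchy--Schwarz inequality and
(\ref{eq:margin}), the number of groups is at least
\begin{equation}
(\oZ/B)\,e^{-o(J)N}\ge\exp\{N[\pa-(1+o(1))J]\}\,.
\label{eq:final}
\end{equation}

For $x\le d$ this completes the proof. For $x>d$ we must still remove the
clusters of dimension above $(1+\epsilon)x$. Convexity and $J(0)=x_0=o(J)$ give
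$J((1+\epsilon)x)\ge(1+\epsilon-o(1))J$. By Theorem~\ref{thm}$(i)$, applied with
$\epsilon/4$, there are at most $\exp\{N[\pa-(1+\epsilon/2)J]\}$ such clusters.
This is negligible compared with (\ref{eq:final}). \qed

\section{Conclusion}
\label{sec:con}

For large $k$, the single function (\ref{eq:J}) describes the sizes of the
clusters of random $k$-SAT:
\begin{enumerate}
\item On the scale $x\asymp e^{-\lambda}$ it reduces to the cavity prediction of
\cite{MRS}, which is thereby proved for all real $m$.
\item On the scale $x\asymp1/k$ the complexity is $\log2-\ha e^{kx}$. The largest
cluster has, to leading order, the same dimension as the largest subcube of
solutions.
\item Near $\alpha_{\rm s}$ the range of sizes shrinks from both ends, and its
lower end leaves zero at $\alpha_{\rm iso}<\alpha_{\rm c}$.
\end{enumerate}
Several questions remain open.
\begin{enumerate}
\item[$(a)$] Our result is asymptotic in $k$. It does not identify $\Sigma$ with
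the cavity prediction at a fixed $k$, and it says nothing about the curves
computed in \cite{MRS} for $k=3$ and $k=4$.
\item[$(b)$] When $\ha\to0$ we have only an upper bound for dimensions above $d$.
We do not know whether the largest clusters remain close to subcubes there.
\item[$(c)$] The method of Sec.~\ref{sec:low} needs neither a symmetry of the
constraints nor any conditioning on the degrees. It may apply to other
asymmetric constraint satisfaction problems.
\end{enumerate}

\appendix

\section{Pairs of configurations: some technical details}
\label{app:pairs}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The left hand side is the $\P_\omega$-expectation of
$\mu_t^n\prod_C\psi(\omega',C)$. Bound $\psi(\omega',C)$ by one unless $C$
supports, in $\omega$, a variable of $\Delta$. The expectation then factorizes
over $v\notin W$, and each $v\notin\Delta$ contributes $\mu_0\ge1/2$.

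Let $v\in\Delta$. Its literal that is active in $\omega$ is inactive in
$\omega'$. At most $5dN$ literals are active in $\omega'$ but not in $\omega$.
The clauses that support $v$ and contain one of them have mean number
$\eta\le5kd\,rt=O(\mu)$. Every other clause supporting $v$ has
$\psi(\omega',C)\le\theta$. The factor of $v$ is therefore at most
\[
e^{-(rt-\eta)}\big(\mu_t+\eta+e^{\theta rt}-1\big)=O(\mu_te^{-rt})\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
On $\cE_t$ we have
$w_t(\omega')\le e^{N(Lt/\alpha+o_N(1))}\prod_C\psi(\omega',C)$. Bounding the
product by one, and counting the choices of $\omega'$, gives the crude estimate
\begin{equation}
\E[Q_t(g);\cE_t]\le\oZ\exp\{N[Lt/\alpha+H(g)+H(x)+o_N(1)]\}\qquad(g\le1/2)\,.
\label{eq:crude}
\end{equation}
If $\ha\ge\epsilon$ and $rt<2\log k$, then $t/\alpha=o(1)$ and $L\ge\epsilon$, so
(\ref{eq:crude}) already proves $(b)$. In proving $(b)$ we may thus assume
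$rt\ge2\log k$. We distinguish three ranges.

\emph{Distance at most $4dN$, with $x\le d$.} Let
$i=|W'\setminus W|=|W\setminus W'|$, and let $f$ be the number of disagreements
outside $W\cup W'$. Then $|\Delta|=i+f$, and there are at most
$\binom Ni\binom{xN}i\binom Nf2^{xN+i}$ choices of $\omega'$. Therefore
\[
\sum_{\omega'}z_t^{|\Delta|}\le2^{xN}e^{z_tN}\sum_i\frac{(2xz_tN^2)^i}{(i!)^2}
\le2^{xN}\exp\{N(z_t+2\sqrt{2xz_t})\}
\le2^{xN}\exp\{N(\sqrt\mu\,x+3z_t/\sqrt\mu)\}\,.
\]
By Lemma~\ref{lem:local}, it remains to check that
$3z_t/\sqrt\mu\le L(1-t/\alpha)+o(x_0)$. Put $u=r(\alpha-t)$. Then
$\mu_t\le\mu+u$, and $L(1-t/\alpha)\ge u/(2k)$ by (\ref{eq:r}). If $u\le\mu$,
then $z_t=O(\mu x_0)$, which suffices and also proves $(a)$. If $u>\mu$ and
$rt\ge2\log k$, then $z_t\le2Ku/k^2$, which suffices as well.

\emph{Distance at most $4xN$, with $x>d$.} Here (\ref{eq:crude}) is enough,
since $H(4x)+H(x)=O(x\log k)=o(J)$ by (\ref{eq:J2}).

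\emph{Distance $gN$, with $4\max\{x,d\}\le g\le k^{-1/2}$.} The assignments
differ on at least $gN/2$ variables outside $W$. So a uniform clause is violated
by $\s'$ and has an active literal in $\omega$ with probability at least
$2^{-k}(1-e^{-kg/2})$. No such clause may be present in $F_t$. Using
$|\Omega|\le\oZ e^{2x_0N}$, these pairs contribute at most $\oZ e^{N\Psi}$, where
\[
\Psi=2x_0+H(g)+H(x)+t\,\big[L/\alpha-2^{-k}(1-e^{-kg/2})\big]+o_N(1)\,.
\]
The bracket is positive, so $\Psi$ is largest at $t=\alpha$. There
$\Psi\le L+O(g\log k)-\epsilon(1-e^{-kg/2})\le L$. Summing over the at most $N$
values of $g$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
It is enough to bound the two expectations on $\cE_t$ by $\oZ^2e^{-7\delta N}$
and $\oZ e^{-4\delta N}$ respectively.

Consider first pairs at distance at most $k^{-1/2}N$. If $\ha\ge\epsilon$, they
contribute at most $\oZ^2e^{-\epsilon JN/3}$, by Lemma~\ref{lem:near}$(b)$ and
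(\ref{eq:margin}). If $\ha<\epsilon$, then $L\le1/5$ and $\oZ\ge e^{0.6N}$, so
(\ref{eq:crude}) suffices.

The other pairs have $\rho_*<\rho\le1-2k^{-1/2}$. Dropping the factors $\mu_t$
and using (\ref{eq:cov}),
\[
\E\,w_t(\omega)w_t(\omega')\le
\exp\Big\{Nt\,\frac{{\rm Cov}_C(\psi,\psi')}{(1-\kappa)^2}\Big\}
\le\exp\{N2^{-k}(1+\rho+8x)^k\}\,.
\]
There are at most $|\Omega|^2e^{-N\rho^2/2}\le\oZ^2e^{N(4x_0-\rho^2/2)}$ pairs of
overlap $\rho$. The quantity $2^{-k}(1+\rho+8x)^k$ is at most
$2^{-k}e^{O(\sqrt k)}$ for $\rho\le k^{-1/2}$, and is $O(e^{-\sqrt k})$ for the
larger values of $\rho$. In both cases it is $o(\rho^2)$, as is $x_0$. These
pairs therefore contribute at most $\oZ^2e^{-N\rho_*^2/3}$, and $\delta=o(\rho_*^2)$.

For the second sum, put $y=x_0^{1/2}/(1-\mu_t)\ge x_0^{1/2}e^{r(\alpha-t)}$.
Under $\P_\omega$, $n$ is binomial with mean at most $e^{-rt}N\le x_0^{1/2}yN$.
Hence $\P_\omega(n>yN)\le(e\,x_0^{1/2})^{yN}\le\exp(-x_0^{1/2}N)$. Multiplying by
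$|\Omega|\le\oZ e^{2x_0N}$ gives the claim.
\end{proof}

\section{On the effect of a single clause}
\label{app:moment}

We prove Lemma~\ref{lem:moment}. The idea is that a literal can be very unlikely
only if, in some clause containing its variable, the other $k-1$ literals are all
unlikely. By (\ref{eq:q}), this implication is a strong contraction.

Fix $t$. For a set $U$ of literals, let $Z(G,U)$ be the sum of $w_t(\omega,G)$
over the configurations in which $\s$ makes all of $U$ true. Put
$Y(G,U)=\max\{\log Z(G,U),\ell\}$, and for a literal $l$ let
\[
D(G,U,l)=Y(G,U)-Y(G,U+l)\,.
\]
The definition of $\ell$ gives $0\le D\le N+|G|$. Adding a clause $C$ multiplies
a weight by at most $2/\mu$, and by at least $\theta$ if $\s$ satisfies $C$. Hence
\begin{equation}
-k^2\le Y(G,U)-Y(G+C,U)\le k^2+\min_{l\in C}D(G,U,l)\,.
\label{eq:lip}
\end{equation}

For $i\le\log N+1$, an \emph{$i$-state} consists of a set $U$ of $i$ literals on
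distinct variables and a fixed list $G_*$ of at most $i(\log N)^2$ clauses. Its
formula is $G=G_*+F_t^U$, where $F_t^U$ consists of the clauses of $F_t$ that
avoid the variables of $U$. A literal is \emph{ordinary} if its variable occurs in
neither $U$ nor $G_*$. All but a fraction $e_N=(\log N)^4/N$ of the literals are
ordinary. Define
\begin{equation}
\chi_i=\sup_{i\text{-states}}\ \E\,\frac1{2N}\sum_{l\ \rm ordinary}D(G,U,l)^4\,.
\end{equation}
Then $\chi_i=O_k(N^4)$. By (\ref{eq:lip}) it is enough to show that
$\chi_0\le e^{O(k)}$.

We first extend (\ref{eq:q}) to $i$-states. The formula $F_t^U$ is distributed as
$F_t$ conditioned on an event of probability at least
$e^{-k\alpha i}=N^{-O_k(1)}$. Adding $G_*$ multiplies each weight by at most
$e^{o_N(1)N}$, and imposing $U$ only removes configurations. So, outside an event
of superpolynomially small probability, the first bound of (\ref{eq:reg}) holds
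for the state with $5\delta$ in place of $6\delta$. If $\log Z(G,U)\ge\ell$ this
implies (\ref{eq:q}), and otherwise $D=0$ for every literal. In either case
\begin{equation}
\mbox{at most a fraction $q$ of the literals have $D(G,U,l)>\log4$.}
\label{eq:qD}
\end{equation}

Fix an $i$-state and an ordinary literal $l$, with variable $v$. Let
$C_1,\dots,C_J$ be the clauses of $G$ that contain $v$; in this appendix $J$
denotes their number. It is Poisson with mean at most $k\alpha$. Given $J$, these
clauses are independent and uniform among those that contain $v$ and avoid the
variables of $U$. Let $G^0$ be $G$ without them, and $G^h=G^0+C_1+\dots+C_h$. The
weights for $G^0$ do not depend on $\s_v$, so $Z(G^0,U)=2Z(G^0,U+l)$. We now use
(\ref{eq:lip}) to remove the $J$ clauses, impose $l$, and put the clauses back:
\begin{equation}
D(G,U,l)\le\log2+2k^2J+\sum_{h=1}^JD_h\,,\qquad
D_h=\min_{l'\in C_h}D(G^{h-1},U+l,l')\,.
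\label{eq:cav}
\end{equation}

The event $J>(\log N)^2$ contributes $o_N(1)$ to the fourth moment. Condition on a
smaller value of $J$ and on $C_1,\dots,C_{h-1}$. Then $G^{h-1}$ is the formula of an
$(i+1)$-state with literal set $U+l$, and $C_h$ is independent of it. Let $f(y)$ be
the number of ordinary literals of that state with $D>y$, divided by $2N$.

For large $N$, the probability that all literals of $C_h$ lie in a given set of
density $z$ is at most $2z^{k-1}$. When (\ref{eq:qD}) holds and $y\ge\log4$, it
follows that
\[
\P(D_h>y\mid G^{h-1})\le2\,(f(y)+e_N)^{k-1}\le2^k\big(q^{k-2}f(y)+e_N^{k-1}\big)\,.
\]
We integrate this against $4y^3\,{\rm d}y$ up to $N+|G^{h-1}|$. Since
$N^4e_N^{k-1}=o_N(1)$, we find
\[
\E[D_h^4\mid J]\le4+2^kq^{k-2}\chi_{i+1}\,.
\]
Apply Minkowski's inequality to (\ref{eq:cav}) given $J$, and then use
$\E J^4\le e^{O(k)}$ and $q\le4k^{-1/3}$. For large $k$ this gives
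\begin{equation}
\chi_i\le e^{O(k)}\big(1+q^{k-2}\chi_{i+1}\big)\le e^{O(k)}+e^{-5}\chi_{i+1}\,.
\end{equation}
After $\lceil\log N\rceil$ iterations, $\chi_0\le e^{O(k)}+N^{-5}O_k(N^4)$, as
required. \qed

\end{document}
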